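\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}
\newtheorem*{mainteo}{Main Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lema}{Lemma}

\title[Existence of essential attractors]{Existence of essential attractors in volume expanding trapping regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Generic diffeomorphisms may have no topological attractors. We prove that a $C^1$-generic diffeomorphism has an essential attractor in every trapping region whose dynamics expands the volume of a dominating bundle, and that generic points of such a region converge to homoclinic classes. There is no restriction on the dimensions of the bundles, no bundle is assumed to be uniformly hyperbolic, and homoclinic tangencies are allowed. In dimension three it follows that every trapping region of a generic diffeomorphism contains an essential attractor or infinitely many sources.
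\end{abstract}

\maketitle

\section{Introduction}

By the work of Araujo \cite{A} and of Pujals and Sambarino \cite{PS1}, a $C^1$-generic surface diffeomorphism has a hyperbolic attractor. From dimension three on, a generic diffeomorphism may have no topological attractor at all. This was discovered by Bonatti, Li and Yang \cite{BLY}; further examples are due to Potrie \cite{P1,P2} and to Bonatti and Shinohara \cite{BS}. In \cite{BLY} and \cite{P1} something takes the place of the missing attractor: a homoclinic class which is accumulated by other classes, but attracts the generic point of a neighborhood. It was proposed in \cite{BLY} to weaken the notion of attractor accordingly. The problem is then whether generic diffeomorphisms have attractors in the weaker sense.

Let $M$ be a closed manifold of dimension $d$. A \emph{trapping region} of $f$ is a nonempty open set $U$ with $f(\overline U)\subset U$. A \emph{quasi-attractor} is a chain recurrence class having a basis of trapping neighborhoods. It is \emph{aperiodic} if it has no periodic point. It is an \emph{essential attractor} if it is the $\omega$-limit set of the generic point of one of its neighborhoods.

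For $C^1$-generic $f$, generic points converge to quasi-attractors \cite{BC}. But there may be uncountably many aperiodic quasi-attractors \cite{BD}, and a priori every quasi-attractor could have a meager basin. This has been excluded far from homoclinic tangencies, where quasi-attractors are homoclinic classes (Yang \cite{Y}) and essential attractors (Bonatti, Gan, Li and Yang, see \cite{CPS}). It has also been excluded for partially hyperbolic sets with one-dimensional center (Crovisier, Potrie and Sambarino \cite{CPS}; see also \cite{CP}). These results need the center to split into lines, which fails in the examples above. For a general dominated splitting on an aperiodic quasi-attractor, Wang \cite{W} showed that generically one of the two bundles is hyperbolic.

We call a compact invariant set \emph{volume expanding} if it has a dominated splitting $E\oplus F$ such that $|\det Df^t|_F|\ge C^{-1}e^{ct}$ for some $C,c>0$ and all $t\geq 0$. A trapping region is volume expanding if its maximal invariant set is. This is an open condition. It is one half of volume hyperbolicity, and the three-dimensional examples without attractors of \cite{BLY,P1,BS} satisfy it.

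\begin{mainteo}
There is a residual subset of $\Diff^1(M)$ whose elements $f$ have the following properties in every volume expanding trapping region $U$.
\begin{enumerate}
\item The region $U$ contains an essential attractor, which is a homoclinic class.
\item There are open sets $O_i$ with dense union in $U$, and quasi-attractors $H_i$ which are homoclinic classes, such that $\omega(x)=H_i$ for generic $x\in O_i$.
\end{enumerate}
\end{mainteo}

In dimension three one gets a statement with no hypothesis on the derivative.

\begin{cor}
If $\dim M=3$, every trapping region of a $C^1$-generic diffeomorphism contains an essential attractor or infinitely many sources.
\end{cor}

The task is to put a periodic point in all the quasi-attractors of some region, robustly. The proof has two independent halves. In the first, the quasi-attractors are assumed to contain unstable discs. We perturb so that each disc contains a Cantor set along which the derivative splits into dominated lines, and then make these lines expanding one at a time, until a periodic point appears. In the second half we produce the unstable discs. If they did not exist, we could lower a certain sum of Lyapunov exponents by a fixed amount infinitely many times.

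Several ideas are borrowed. The selection of orbits inside expanding arcs comes from \cite{BV,PS2}, and is used in \cite{P1}. The exchange of directions in Section~\ref{s.drop} is due to Ma\~n\'e and to Bochi and Viana \cite{BoV}. The use of many simultaneous coincidences to defeat a union bound, in Section~\ref{s.count}, is inspired by Tsujii \cite{T}.

\subsection{Some questions related with the result}
We do not solve the existence problem for all generic diffeomorphisms. The theorem reduces it to a question about closing orbits: for generic $f$, is an aperiodic quasi-attractor which is not accumulated by sinks volume expanding? We also do not know whether the number of quasi-attractors in $U$ is finite, or whether our attractors are attractors in the sense of Milnor (compare \cite[Question 2]{P2}).

\subsection{Organization of the paper}
Section~\ref{s.red} derives the theorem from two propositions. The first is proved in Sections~\ref{s.trees} and~\ref{s.per}, and the second in Sections~\ref{s.count} and~\ref{s.drop}. Section~\ref{s.three} proves the corollary.

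\section{Reduction to two perturbation results}\label{s.red}

The number $L\ge2$ bounds $\|Dg^{\pm1}\|$ for all maps considered. Singular values $\sigma_i$ and Lyapunov exponents $\lambda_i$ are listed in decreasing order. Nearby tangent spaces are identified by the exponential map. When a bounded number of iterates of sets of diameter $O(r)$ is involved and $r\to0$, we replace $f$ by its derivative. The errors are $o(r)$ for positions and $o(1)$ for derivatives.

A quasi-attractor contains the unstable sets of its points. If $V_j$ are trapping regions with $\overline V_{j+1}\subset V_j$, their intersection contains a quasi-attractor. For generic $f$ there are countably many periodic points, a class with a periodic point is a homoclinic class, and $\omega(x)$ is a quasi-attractor for generic $x$ \cite{BC}. Let $\cT$ be the family of finite unions of elements of a countable basis of $M$. Every trapping region contains one in $\cT$ with the same maximal invariant set.

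A point $x$ is \emph{$m$-unstable} for $g$ if, for some $l\le m$, the closure of its orbit has an invariant splitting $E'\oplus F'$ with $F'\neq0$ and
\[
\|Dg^l|_{E'(y)}\|\,\|Dg^{-l}|_{F'(g^ly)}\|\le\tfrac12,\qquad
\prod_{j=0}^{t-1}\|Dg^{-l}|_{F'(g^{-jl}x)}\|\le2^{-t}
\]
for all $y$ in that closure and all $t\ge1$. This is a closed condition on $(g,x)$. The point is \emph{unstable} if it is $m$-unstable for some $m$. By the maximal ergodic theorem:
\begin{itemize}
\item[$(*)$] if the support of an ergodic measure has a dominated splitting $E'\oplus F'$ with positive exponents along $F'\neq 0$, it contains an unstable point.
\end{itemize}

\begin{prop}\label{p.A}
Let $\Lambda$ be an aperiodic volume expanding quasi-attractor of $f$, let $\cU$ be a $C^1$-neighborhood of $f$, and let $m\ge1$. Then $\Lambda$ has arbitrarily small trapping neighborhoods $V\in\cT$ with the following property. Every $C^0$-neighborhood of $f$ contains a nonempty $C^1$-open set $\cV\subset\cU$ such that, for $g\in\cV$, each quasi-attractor in $V$ with an $m$-unstable point has a periodic point.
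\end{prop}

Given an open set $O$, call $V\in\cT$ \emph{admissible} for $g$ if it is trapping and meets the forward orbit of $O$. This condition is $C^0$-open in $g$.

\begin{prop}\label{p.B}
Let $U$ be admissible and volume expanding for all $g$ in a nonempty open set $\cU$. There are a nonempty open set $\cU'\subset\cU$, an integer $m$, and a region $V\subset U$ admissible on $\cU'$, such that for $g\in\cU'$ the maximal invariant set of every admissible $V'\subset V$ contains an $m$-unstable point.
\end{prop}

\begin{lema}\label{l.iso}
Let $f$ be generic. If all quasi-attractors in a trapping region $V$ have periodic points, one of them is an essential attractor.
\end{lema}

\begin{proof}
It suffices to find a trapping region in $V$ with only one quasi-attractor. If there is none, every trapping region in $V$ contains a smaller one missing any given periodic orbit. A nested sequence of regions avoiding all periodic orbits in turn then yields an aperiodic quasi-attractor.
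\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix $O,U\in\cT$. Say that a quasi-attractor is \emph{reached from $O$} if all its trapping neighborhoods meet the forward orbit of $O$. Consider the open set of maps for which $U$ is admissible and volume expanding. We claim that the following holds on an open and dense subset of it: there is an admissible $V\subset U$ in which every quasi-attractor reached from $O$ has a periodic point.

Indeed, in any open subset take $\cU',V,m$ from Proposition~\ref{p.B}. For maps in $\cU'$, every quasi-attractor in $V$ reached from $O$ has an $m$-unstable point. If none of them is aperiodic, the property holds on $\cU'$. Otherwise apply Proposition~\ref{p.A} to an aperiodic one. This proves the claim.

Let $f$ be generic, with this property for all pairs $(O,U)$ to which it applies. We may assume that the region of the theorem is in $\cT$. Taking $O=U$ and using Lemma~\ref{l.iso} gives (1). Letting $O$ vary shows that for generic $x\in U$ the set $\omega(x)$ is one of the countably many quasi-attractors $H_i$ with a periodic point. The basin of $H_i$ is a $G_\delta$ set. By Baire's theorem, (2) holds with $O_i$ the interior of its closure in $U$.
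\end{proof}

\section{Construction of dominated trees}\label{s.trees}

A \emph{$(k,\Theta)$-tree} for $g$ is a family of $C^1$ arcs $I_w$ and times $t_w$, indexed by finite words in $\{0,1\}$, with $I_{w0},I_{w1}\subset I_w$ and $t_\emptyset=0$, such that:
\begin{itemize}
\item[(T1)] $0<t_{wa}-t_w\le\Theta$ for $a=0,1$. The arc $g^{t_w}I_w$ has length at most $\Theta$. Its subarcs $g^{t_w}I_{w0}$ and $g^{t_w}I_{w1}$ are disjoint, and they and the gap between them have length at least $1/\Theta$.
\item[(T2)] If $y\in I_w$, $0\le s\le s+t\le t_w$, $A=Dg^t(g^sy)$, and $v$ is the unit tangent to $g^sI_w$ at $g^sy$, then
\[
\frac{\sigma_i(A)}{\sigma_{i+1}(A)}\ge\frac{e^{t/\Theta}}\Theta\quad(i<d),\qquad
|Av|\ge\frac{\sigma_1(A)}\Theta,\qquad
\sigma_k(A)\ge\frac{e^{t/\Theta}}\Theta.
\]
\end{itemize}
We use the usual properties of sequences of matrices with such gaps \cite{BG}. They have a dominated splitting into lines $E_1,\dots,E_d$, the fastest first, and $\sigma_i$ of a product is comparable to its norm on $E_i$. These properties and the associated cones persist under small perturbations of the sequence. All constants depend only on $\Theta$ and $L$.

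\begin{prop}\label{p.tree}
Proposition~\ref{p.A} holds with ``has a periodic point'' replaced by ``contains a $(1,\Theta)$-tree'', where $\Theta$ is uniform on $\cV$.
\end{prop}

We will scatter tiny balls in $M$, each carrying a linear map close to the identity. An arc will be able to avoid the balls while it grows, and then to hit one carrying whichever map it needs.

\subsection{Constants}
Fix $\eps>0$, small in terms of $\cU,m,L,d$. By volume expansion there is $c\in(0,1/(4m))$ such that $\|Df^t(x)\|\ge C^{-1}e^{ct}$ on a trapping neighborhood of $\Lambda$.

A complete flag $\xi=(\xi_1\subset\dots\subset\xi_d)$ is \emph{$\alpha$-transverse} for a linear map $A$ if $|\det A|_{\xi_i}|\ge\alpha\|\wedge^iA\|$ for all $i$. Let $Q$ be a uniformly random rotation within $\eps/4$ of the identity. The probability that $Q\xi$ is not $\alpha$-transverse for $A$ has a bound $p(\alpha)$, independent of $A$ and $\xi$, which tends to $0$ with $\alpha$. Indeed, the component of the multivector $Q\xi_i$ on the top singular multivector of $A$ belongs to a compact family of nonzero analytic functions of $Q$. For the line $\xi_1$ alone the probability is at most $C\alpha$. Choose successively $\alpha_0$, $J\geq 2$ and $\alpha_1<\alpha_0$ with
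\[
p(2\alpha_0)<\tfrac14,\qquad \alpha_0^4e^{J\eps/(4d)}\ge8,\qquad Jp(2\alpha_1)<\tfrac14 .
\]
Let $R$ be large, and set
\[
n=\lceil2c^{-1}\log R\rceil,\quad t_0=\lceil15c^{-1}\log n\rceil,\quad K=R^{1/(8d)},\quad\Gamma=(2L)^{Jn}.
\]
In this section constants $C$ do not depend on $R$. Note that $L^{t_0}=n^{O(1)}$, whereas $K$ is exponential in $n$. Let $\cH$ be an $n^{-4}$-dense subset, of cardinality $n^{O(1)}$, of the matrices within $\eps$ of the identity. Choose $V$ so that $\overline V$ has no periodic point of period at most $n$. Finally let $r$ be very small.

\subsection{The perturbation}
Take a maximal $Kr$-separated set of \emph{sites} in $M$. To each site $a$ we attach a \emph{center} $z\in B(a,2Kr)$ and a \emph{label} $H\in\cH$, acting through an orthonormal frame. Take a diffeomorphism supported in $B(z,3r)$, equal to $y\mapsto z+H(y-z)$ on $B(z,2r)$, and $C\eps$-close to the identity. Let $h$ be the composition of all of these. Their supports have bounded multiplicity, so $h\circ f\in\cU$. Moreover $h\to\mathrm{id}$ uniformly as $r\to0$.

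A ball of radius $Kr$ contains boundedly many centers. So if $\rho\le Kr$, the proportion of a segment of length $\ell$ which lies within $\rho$ of a center is at most
\begin{equation}\label{e.sparse}
C\rho\Big(\frac1\ell+\frac1{Kr}\Big).
\end{equation}
The same holds for uniformly Lipschitz graphs over segments.

A center is \emph{isolated} if no other center lies within $10r$ of it. A point $y$ is \emph{$(s,a)$-free} if the distance from $f^jy$ to the centers exceeds $an^5r$ for $-s\le j<0$, and exceeds $10aL^{t_0}r$ for $0<j\le t_0$.

\begin{lema}\label{l.forest}
The centers and labels can be chosen with the following property. Let $S$ be a segment of length $R^{3/4}r$ centered in $\overline V$, and let $s\le n$. If half of $S$ is $(s,3)$-free, then for each $H\in\cH$ some $(s,1)$-free point of $S$ lies within $r/4$ of an isolated center with label $H$.
\end{lema}

\begin{proof}
Choose centers and labels independently and uniformly. Take a net of midpoints of mesh $R^{-C}r$ and a net of directions of mesh $R^{-C}$, with $C$ large. It suffices to prove the statement for these segments, with $(s,2)$-free in both hypothesis and conclusion, and with $r/8$ in place of $r/4$.

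Fix $S,s,H$ and condition on the data of the sites farther than $3Kr$ from $S$. By the choice of $V$, the sets $f^jS$ with $0<|j|\le n$ are at a distance from $S$ that is bounded below independently of $r$. So the free points are now determined. If they fill half of $S$, choose $R^{3/4}/(CK)$ of them, pairwise $10Kr$ apart. Each is within $r/8$ of an isolated center with label $H$ with probability at least $1/(CK^d|\cH|)$, and these events are independent. Hence the statement fails for $S,s,H$ with probability at most $\exp(-R^{1/3})$.

This failure depends only on sites within $L^nRr$ of $2n+1$ points of one orbit. It therefore shares variables with at most $R^C$ other failures. The Lov\'asz local lemma \cite{AS} concludes.
\end{proof}

\begin{lema}\label{l.block}
Let $\gamma\subset V$ be an arc of length in $[r/2,2r]$ through $x$, whose tangents are within $\Gamma^{-7}$ of a unit vector $v$. Suppose that $f^t\gamma$ is $5r$-far from the centers for $1\le t\le t_0$, and that for some $\tau$
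\begin{equation}\label{e.stop}
\|Df^\tau(x)\|\ge R/2,\qquad
n^{-3}\|Df^t(x)\|\le|Df^tv|,\quad \|Df^t(x)\|\le2LR\quad(t\le\tau).
\end{equation}
Then, for each $H\in\cH$, each third of $\gamma$ contains an arc $\gamma'$ such that:
\begin{itemize}
\item $f^t\gamma'$ is $4r$-far from the centers for $0<t<\tau$;
\item $f^\tau\gamma'$ has length $r$ and lies in $B(z,r)$, where $z$ is isolated with label $H$;
\item $f^tB(z,3r)$ is $5r$-far from the centers for $1\le t\le t_0$.
\end{itemize}
\end{lema}

\begin{proof}
We have $t_0<\tau\le n$. The bound on the tangents lets us treat all the arcs as segments. For $t_0<t<\tau$ the length of $f^t\gamma$ is at least $n^{11}r$. For $\tau\le t\le\tau+t_0$ it is at least $R^{0.9}r$. Put $s=\tau-t_0-1$. By \eqref{e.sparse}, the proportion of $f^\tau\gamma$ which is not $(s,3)$-free tends to $0$ as $R\to\infty$. So Lemma~\ref{l.forest} applies to a segment in each third. Let $f^\tau\gamma'$ be the arc of length $r$ around the point it gives. By \eqref{e.stop}, the arcs $f^t\gamma'$ with $t\le\tau$ have length at most $n^4r$. The three properties follow from freeness and from the hypothesis on the first $t_0$ iterates.
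\end{proof}

\subsection{Growing the tree}
Given a flag $\xi$, take orthonormal coordinates $x_j$ adapted to it, and set $x_j'=\Gamma^{3j}x_j$. Let $\mathcal C(\xi)$ be the cone of aperture $\Gamma^{-10}$ around $\xi_1$ in the coordinates $x'$. A pair $(\gamma,\xi)$ is \emph{ready} if $\gamma$ satisfies the hypotheses of Lemma~\ref{l.block} with $v\in\xi_1$, is tangent to $\mathcal C(\xi)$, and $\xi$ is $\alpha_0$-transverse for $Df^\tau(x)$. Let $\cV$ be a very small $C^1$-neighborhood of $h\circ f$.

\begin{lema}\label{l.grow}
For $g\in\cV$, the arc of a ready pair is the root of a $(1,\Theta)$-tree, with $\Theta$ uniform.
\end{lema}

\begin{proof}
Let $A_0=Df^\tau(x)$. Continue the $f$-orbit of $x$ by $J$ further blocks, each stopped when the norm of its derivative first exceeds $R$. Call these derivatives $A_1,\dots,A_J$. For independent random rotations $Q_1,\dots,Q_J$ as above, put $\xi^0=\xi$ and $\xi^j=Q_jA_{j-1}\xi^{j-1}$. With positive probability:
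\begin{itemize}
\item $\xi^1$ is $\alpha_0$-transverse for $A_{J-1}Q_{J-1}\cdots Q_2A_1$;
\item $\xi^j$ is $2\alpha_1$-transverse for $A_j$ when $1\le j<J$, and $\xi^J$ is $2\alpha_0$-transverse for $A_J$;
\item for $1\le j\le J$, the line $\xi^j_1$ satisfies \eqref{e.stop} in its block, with $2n^{-3}$ in place of $n^{-3}$.
\end{itemize}
Fix such rotations. Let $D_j$ be diagonal in an orthonormal frame of $\xi^j$, with entries $e^{-i\eps/(4d)}$, and let $H_j=D_jQ_j$. The map $B=H_JA_{J-1}\cdots H_1A_0$ is triangular in the frames of $\xi^0$ and $\xi^J$. For an $\alpha$-transverse flag, the $i$-th diagonal entry is within a factor $\alpha^{-1}$ of $\sigma_i$. Thus the moduli $b_i$ of the diagonal entries of $B$ satisfy $b_i/b_{i+1}\ge\alpha_0^4e^{J\eps/(4d)}\ge8$. Also $b_1\ge8$.

Now replace each $H_j$ by a nearest label. Near an $\alpha_1$-transverse flag, the action of $A_j$ on flags and the logarithms of its diagonal entries are Lipschitz, with a constant depending only on $\alpha_1$. So the flags and the numbers $\log b_i$ change by $O(n^{-4})$. The last two conditions survive without the factor $2$, and $b_1\geq 4$, $b_i/b_{i+1}\ge4$. In the coordinates $x'$, the off-diagonal entries of $B$ are at most $\Gamma^{-1}b_d$. Hence $B$ sends $\mathcal C(\xi^0)$ well inside $\mathcal C(\xi^J)$, and any sequence of such matrices is uniformly dominated with expanding first direction.

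Apply Lemma~\ref{l.block} $J$ times, with the labels $H_1,\dots,H_J$. Meanwhile angles grow by at most $\Gamma^2$, so its hypotheses hold each time. The first time we use both the first and the last third of $\gamma$. We get two separated subarcs along which the derivative of $g$ is as close to $B$ as we wish, and whose images are ready. Repeating this gives the tree.
\end{proof}

\begin{lema}\label{l.first}
For $g\in\cV$, a quasi-attractor in $V$ with an $m$-unstable point $x$ contains the arc of a ready pair.
\end{lema}

\begin{proof}
Since $\eps$ is small, the matrices $Df$ along the $g$-orbit of $x$ have a dominated splitting $\tilde E\oplus\tilde F$ close to $E'\oplus F'$. Its rate of domination is at least $c$, and $\|Df^{-t}|_{\tilde F(x)}\|\le Ce^{-ct}$. The quasi-attractor contains the local unstable disc of $x$ tangent to $F'$. Its size is independent of $r$, and its backward iterates are tangent to a fixed cone around $\tilde F$.

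Let $N=C'n$ with $C'$ large. In the $N$-th preimage of this disc take a Lipschitz graph $\gamma$ over a segment of $\tilde F$ of length $RL^{2N}r$. Its first $N+t_0$ images by $f$ are Lipschitz graphs over segments of length at least $Kr$. From time $N-n$ to time $N$ their slopes are below $\Gamma^{-3d-20}$.

By \eqref{e.sparse}, most points of $f^N\gamma$ are $(N,4)$-free. Take a subarc $S$ of length $R^{3/4}r$ on which this still holds. For $n\le j\le N$, the arc $f^{-j}S$ has length at most $r$, so it avoids all the balls. Apply Lemma~\ref{l.forest} to $S$ with $s=n$. The arc of length $r$ around the resulting point has backward images of length at most $Cr$, so they avoid the balls too. Thus its preimage in $\gamma$ follows, under $g$, its $f$-orbit until it meets a label of our choice. Complete the direction of $S$ to a flag, and choose this label as $H_J$ was chosen above. The resulting pair is ready.
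\end{proof}

Lemmas~\ref{l.grow} and~\ref{l.first} prove Proposition~\ref{p.tree}.

\section{From trees to periodic points}\label{s.per}

The branches of a tree define a Cantor set $X_0$. The \emph{limit set} of the tree is $\bigcap_T\overline{\bigcup_{t\ge T}g^tX_0}$. It is compact and invariant. It has a dominated splitting into lines, the first $k$ of which are uniformly expanded. If $k=d$, it consists of periodic sources. So Proposition~\ref{p.A} follows from Proposition~\ref{p.tree} and $d-1$ applications of the next statement.

\begin{prop}\label{p.up}
Given a nonempty open set $\cV$, a constant $\Theta$ and $k<d$, there are a nonempty open set $\cV'\subset\cV$ and $\Theta'$ with the following property. For $g\in\cV'$, each aperiodic quasi-attractor containing a $(k,\Theta)$-tree contains a $(k+1,\Theta')$-tree.
\end{prop}

Fix a $C^2$ map $f\in\cV$. Fix $\eps$, small in terms of $\Theta$ and $L$, so that $\cV$ contains the $C^1$-ball $\mathcal B$ of radius $\eps$ around $f$. We first show that the line $E_{k+1}$ is almost not contracted.

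\begin{lema}\label{l.nonneg}
Given $\eta>0$, for every large $T$ the following holds for all $g\in\mathcal B$ sufficiently $C^0$-close to $f$. If $Y$ is the limit set of a $(k,\Theta)$-tree in an aperiodic quasi-attractor of $g$, then $\sigma_{k+1}(Df^T)>e^{-\eta T}$ on $Y$.
\end{lema}

\begin{proof}
Otherwise there are $T_j\to\infty$ and counterexamples $g_j$, $y_j\in Y_j\subset\Lambda_j$, such that the first $T_j$ iterates of $g_j$ and $f$ are $1/j$-close. Pass to a Hausdorff limit of the $Y_j$. On it $f$ has a dominated splitting into lines, with the first $k$ expanded and with constants depending only on $\Theta$ and $L$. The associated cones are preserved nearby by all maps of $\mathcal B$.

The orbit segments of the $y_j$ give an $f$-invariant measure on this set with $\lambda_{k+1}<0$. Take an ergodic component $\nu$ with the same property. It is hyperbolic and its hyperbolic splitting is dominated. By \cite[Proposition 1.4]{C}, it is a limit, both weakly and for the Hausdorff distance between supports, of hyperbolic periodic orbits of the same index. By Pliss' lemma these have points with stable discs of uniform size. The points of $Y_j$ have $k$-dimensional strong unstable discs of uniform size, contained in $\Lambda_j$. Hence there are one periodic point $q$ of $f$, and such discs $D_j\subset\Lambda_j$, converging to a Lipschitz disc in the unstable cone which crosses $W^s_{\rm loc}(q)$.

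Take small boxes along the orbit of $q$ which $f$ stretches across one another in the usual way. A fixed $f$-iterate of the limit disc crosses one of them in the unstable direction. Both properties are $C^0$-open. So for large $j$ some point of $D_j$ has a $g_j$-orbit which eventually stays in the boxes. Let $Z\subset\Lambda_j$ be its $\omega$-limit set.

Consider two points of $Z$ in the same box. The difference of their orbits is bounded for all times. It evolves by matrices $2\eps$-close to those of $Df$ along $q$. For these matrices the first $k$ lines are expanded and, by domination, the last $d-k-1$ are contracted. So the difference always lies in the narrow cone around $E_{k+1}$. The coordinate along $E_{k+1}$ therefore orders the points of $Z$ in this box. The order is preserved by $g_j^{2\pi}$, where $\pi$ is the period of $q$. The largest point is then periodic, a contradiction.
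\end{proof}

\subsection{The perturbation}
For $N$ large and $N\le t\le t_w$, the tangent of $g^tI_w$ at a point $y$ is close to the longest axis $e(y)$ of the image of the unit ball by $Df^N(f^{-N}y)$. This follows from (T2). The line field $e$ is continuous on the compact set where this ellipsoid has $\sigma_1\ge2\sigma_2$. Cover $M$ by finitely many almost isometric charts in which $e$, where defined, is close to the direction $(1,\dots,1)$. Take a subordinate partition of unity.

Let $b$ be a large integer and $\kappa=L^{-3\Theta b}$. Constants $C$ will not depend on $b$ or $r$. Take a smooth $1$-periodic function $\varphi$ with $|\varphi|\le1$, $|\varphi'|\le2/\kappa$, and $\varphi'=1$ outside $[0,\kappa]+\mathbb Z$. Glue the vector fields $r(\varphi(y_1/r),\dots,\varphi(y_d/r))$ of the charts into a vector field $X$. The sets $\{y_i/r\in[0,\kappa]+\mathbb Z\}$ form a bounded number of families of \emph{walls}. We have $|X|\le Cr$ and $\|DX\|\le C/\kappa$. Off the walls, $DX=I+O(r)$.

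Put $\eps'=\eps\kappa/C$ with $C$ large. Let $\cV'\subset\mathcal B$ be a very small neighborhood of $\exp(\eps'X)\circ f$. Along orbits avoiding the walls, the perturbation multiplies the derivative by $1+\eps'$ at each step, up to errors which vanish with $r$.

\begin{lema}\label{l.prune}
If $b$ is large and $r$ is small, any $(k,\Theta)$-tree of $g\in\cV'$ has a binary subtree, with nodes in the generations divisible by $b$, whose branches avoid the walls at all times $t\ge N$. Its arcs $g^tI_w$ avoid the walls and have length at most $r$ for $N\le t\le t_w-T(r)$, where $T(r)$ does not depend on the tree.
\end{lema}

\begin{proof}
Write $|\cdot|$ for length. We claim that if $N\le t\le t_w$, $\beta\ge\kappa$ and $I\subset I_w$ is an arc, then
\begin{equation}\label{e.dist}
|g^tI|\le\beta r\quad\Longrightarrow\quad|g^{t_w}I|\le C\beta r/|g^tI_w|.
\end{equation}
We may assume $|g^tI|=\beta r$. Take a point $y\in I_w$ on a branch. Let $\pi_s$ be the coordinate along $E_1$ for the sequence $Df(g^sy)$, and let $a_s$ be the multiplier on $E_1$. Apart from boundedly many final times, the arcs $g^sI_w$ are short, and the chord $u_s$ of $g^sI$ satisfies $|\pi_su_s|\asymp|g^sI|$. Since $f$ is $C^2$ and $d(f,g)\le C\eps'r$,
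\[
\pi_{s+1}u_{s+1}=a_s\,\pi_su_s\,\big(1+O(|g^sI_w|)+O(\eps'r/|g^sI|)\big).
\]
Lengths grow exponentially and $\eps'\ll\kappa$, so the errors are small and have bounded sum. The same formula holds for $I_w$ itself. Taking the ratio gives \eqref{e.dist}.

Choose $C_0$ so that an arc of length at most $r/C_0$, with tangents close to $e$, meets each family of walls inside one subarc of length at most $C\kappa r$. From now on use only the generations divisible by $b$, and write $w^-$ for the parent of $w$. The $2^b$ children of $w$ have, at time $t_w$, lengths and mutual gaps at least $L^{-\Theta b}/\Theta$.

Say that $t\in[N,t_{w^-}]$ is \emph{decided at $w$} if $|g^tI_w|\le r/C_0<|g^tI_{w^-}|$. For small $r$, each $t\ge N$ is decided at some node of each branch, with a delay bounded in terms of $r$. If $t$ is decided at $w$, then \eqref{e.dist} applied to $w^-$ gives $|g^tI_w|\ge L^{-\Theta b}r/C$. This has two consequences. First, at most $Cb$ times are decided at $w$. Second, by \eqref{e.dist}, a subarc of length $C\kappa r$ at time $t$ has length at most $CL^{-2\Theta b}$ at time $t_w$, so it meets at most one child of $w$.

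Hence at most $Cb$ children meet a wall at a time decided at $w$. If $2^b\ge Cb+2$, we can keep two of the others at each node.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.up}]
After fixing $b$ and $\eps'$, apply Lemma~\ref{l.nonneg} with $\eta=\eps'/4$ and $T$ large. Then take $r$ small. Prune the tree by Lemma~\ref{l.prune}. For $t$ large and $t+T\le t_w-T(r)$, the arcs $g^tI_w$ are close to the limit set and avoid the walls for the next $T$ steps. So $\sigma_{k+1}(Dg^T)\ge e^{\eps'T/2}$ on them. Singular values along the tree are multiplicative up to a constant, and $T$ is large, so $\sigma_{k+1}$ grows at a uniform exponential rate. The last $T(r)+T$ steps only affect the constant. Restarting the pruned tree at a deep node gives a $(k+1,\Theta')$-tree.
\end{proof}

\section{Counting preimages along strong stable leaves}\label{s.count}

In this section we start from a volume expanding set on which $E$ is uniformly contracted. We let $U$ be a small trapping neighborhood of it, and $\cU$ a small neighborhood of the map. With an adapted metric \cite{G}, all $g\in\cU$ preserve the same narrow cones near $\overline U$.

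Each $x\in\overline U$ has a local strong stable leaf $W_g(x)$ of fixed small radius $\delta$, tangent to a bundle $E_g$. On it $g$ contracts distances by a fixed factor. The leaf consists of the points whose forward orbit stays $\delta$-close to that of $x$, with difference in the stable cone. So it depends continuously on $(g,x)$, even for the $C^0$ topology on $\cU$. Put $J_g^t=|\det Dg^t|/|\det Dg^t|_{E_g}|$. Then $J^t_g\ge C^{-1}e^{ct}$.

For a trapping region $V\subset U$ and a continuous weight $w>0$, set
\[
Z_N(g,V,w)=\sup_{x\in\overline V}\ \inf\ \sum_i\sup_{W_g(x_i)}w .
\]
The infimum is over finite covers of $g^{-N}(\overline{W_g(x)})\cap g(\overline V)$ by leaves $W_g(x_i)$ with $x_i\in V$. By compactness, $Z_N$ is upper semicontinuous in $(g,w)$ for the $C^0$ topologies. Hence
\[
P(g,V)=\inf_N\frac1N\log Z_N(g,V,1/J_g^N)
\]
is upper semicontinuous in $g$ for the $C^1$ topology.

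Fix $f\in\cU$, and let $g\in\cU$ be $C^0$-close to $f$. Let $m_x^T$ be the measure on $g^{-T}W_g(x)\cap V$ with density $\prod_{j<T}J^1_f(g^jy)^{-1}$ with respect to leaf volume. This density is at most $Ce^{-cT}$. Write $m^T(A)=\sup_{x\in\overline V}m^T_x(A)$.

Suppose $Z_N(f,V,e^\phi/J_f^N)<e^{pN}$. By semicontinuity and induction on the covers, for $jN<T$ and $A\subset V$,
\begin{equation}\label{e.iter}
\int_A\exp\Big(\sum_{i=1}^j\phi(g^{T-iN}y)\Big)dm^T_x(y)\le e^{pjN}m^{T-jN}(A).
\end{equation}
In particular, if $P(f,V)<p$ then
\begin{equation}\label{e.sub}
m^T(A)\le Ce^{pt}m^{T-t}(A)\quad(0\le t\le T),\qquad m^T(V)\le Ce^{pT}.
\end{equation}
If $g=f$ is $C^2$, the image of $m^T_x$ on $W_f(x)$ has density $|\det Df^{-T}|$. Absolute continuity of the strong stable foliation gives $\vol V\le Cm^T(V)$, so $P(f,V)\ge0$. By semicontinuity, $P\ge0$ for all maps.

Call $g$ \emph{$\eta$-neutral} if $J_g^t(y)$ and $\prod_{j<t}J^1_f(g^jy)$ differ by a factor at most $Ce^{\eta t}$ for $y\in V$. For such $g$ we can bound $Z$ in terms of $m$. Choose $T_0$ with $g^{T_0}W_g(x)\subset V$ for all $x\in\overline V$. Suppose that $\tilde w(y)\ge\sup_{W_g(x)}w$ whenever $y\in g^{T_0}W_g(x)$ and $x\in V$. Then
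\begin{equation}\label{e.conv}
Z_{T+T_0}(g,V,w/J_g^{T+T_0})\le Ce^{2\eta T}\sup_x\int\tilde w\,dm^T_x .
\end{equation}
To see this, let the $x_i$ be a maximal $\delta/2$-separated set along the leaves. The discs of radius $\delta/5$ around them are disjoint. Their images by $g^{T_0}$ lie in $V$ and have volume bounded below, and the density varies by a factor $e^{o(T)}$ on each.

\subsection{A random perturbation}
The next lemma shows that, after a suitable perturbation, a set of small expected volume is small on the preimage of \emph{every} stable leaf.

Fix $p>P(f,V)$, constants $\eta,\eps_1,K>0$, a number $a$, and an integer $n\ge1$. Fix an open set $\mathcal N$ met by every $f$-orbit segment of length $n$. For small $r$ put $T=\lfloor K\log(1/r)\rfloor$. Let $f_r$ be diffeomorphisms converging uniformly to $f$, and let $\zeta_r$ be uniformly bounded functions. Assume that $Df_r$ and $\zeta_r$ have oscillation $o(1)$ on balls of radius $r^2$.

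Take a maximal $r$-separated set in $\mathcal N$, whose points we call \emph{cells}. For each cell $u$ take a bump function $\chi_u$ equal to $1$ on $B(u,2r)$ and supported in $B(u,3r)$. Take independent vectors $t_u$, uniform in the ball of radius $\eps_1r$, with $\eps_1$ small. Set
\[
h=\exp\Big(\sum_u\chi_ut_u\Big),\qquad g=h\circ f_r .
\]
Assume that $g$ always belongs to $\cU$ and is $\eta$-neutral, with uniform constant. Birkhoff sums $S_t$ are taken along $g$. Call $y$ \emph{simple} if its first $T-n$ iterates are pairwise $10r$ apart. Suppose that for each $y$ near $\overline V$, the probability that $y$ is simple and $S_{T-n}\zeta_r(y)\ge(a-\eta)T$ is at most $\beta$.

\begin{lema}\label{l.noise}
There is $\alpha\in(0,1)$, depending only on $\cU$, such that for small $r$ some choice of the $t_u$ satisfies
\[
m^T\{S_{T-n}\zeta_r\ge aT\}\le M_0:=r^\alpha e^{pT}+r^{-4d-4}e^{\eta T}\beta .
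\]
\end{lema}

\begin{proof}
\emph{Step 1: non-concentration.} Let $A\subset V$ and $j\le T$. Suppose that $g^jA$ meets each local leaf in a set of diameter $O(r)$. Put $j_0=\lfloor\log(1/r)/(2\log L)\rfloor$. During $j_0$ backward steps such a set has diameter $O(r^{1/2})$, so it stays in a single leaf. If $j\ge j_0$, this gives $m^j(A)\le Ce^{-cj_0}e^{pj}$. If $j<j_0$, it gives $m^j(A)\le Cr^{1/2}$. By \eqref{e.sub},
\begin{equation}\label{e.frost}
m^T(A)\le Cr^{2\alpha}e^{pT}
\end{equation}
for some $\alpha$ depending only on $c$ and $L$. This applies to the set where $g^jy$ lies in a given ball of radius $100r$. It also applies to the set where $d(g^jy,g^{j'}y)\le100r$ for a given $j'>j$, because $g^{j'-j}$ contracts distances on local leaves.

\emph{Step 2: a failure produces many independent cells.} Suppose the conclusion fails. Each orbit is well inside $\mathcal N$ at one of the times in $(T-n,T]$. So there are such a time $T'$, a point $x$, and a set of $m_x^{T'}$-measure at least $M_0/C$, on which $S_{T-n}\zeta_r\ge aT$ and $g^{T'}y$ is within $r$ of a cell $u(y)$.

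Let $T_1=K_1T$, where $K_1$ and an integer $q$ are constants fixed below. Sample $y_1,\dots,y_q$ independently from this set, with the normalized measure. We have $M_0\ge r^\alpha e^{pT}$ and $T_1=O(\log(1/r))$. So by \eqref{e.frost}, with probability tending to $1$:
\begin{itemize}
\item the iterates of each $y_i$ up to time $T'$ are pairwise $50r$ apart;
\item $g^ty_i$ is $50r$-far from $u(y_j)$ for $0\le t\le T'+T_1$, unless $i=j$ and $t=T'$;
\item the iterates of $x$ up to time $T_1$ are $50r$-far from all the $u(y_j)$.
\end{itemize}
There are $O(r^{-d})$ cells. So, also with probability tending to $1$, each $u(y_i)$ receives a proportion at least $r^{d+1/2}$ of the measure. Condition on the values $u(y_i)$. We obtain a set $\Sigma$ of $q$ cells, pairwise $40r$ apart and avoided by $x$, with the following property. Each of them receives measure at least $r^{d+1/2}M_0/C$ from points $y$ which satisfy the first condition and avoid $\Sigma$ except at time $T'$.

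\emph{Step 3: removing the dependence on $\Sigma$.} Let $g_\Sigma$ be the map obtained by setting $t_u=0$ for $u\in\Sigma$. Let $B_\Sigma$ be the set of points near $\overline V$ which, for $g_\Sigma$, are simple, satisfy $S_{T-n}\zeta_r\ge(a-\eta)T$, and stay $10r$-far from $\Sigma$ before time $T'$. Let $\rho_\Sigma$ be the density of the image of $\vol|_{B_\Sigma}$ by $f_r\circ g_\Sigma^{T'-1}$. Approximate $x$ by a point $\hat x$ in a fixed net of mesh $L^{-4T_1}$. Let $\hat W$ be the stable leaf of $\hat x$ for $g_\Sigma$, of radius $2\delta$.

Take $y$ as in Step 2 and put $z=g^{T'}y$. For $T_1$ steps, the forward orbits of $z$ and of $x$ are the same under $g$ and $g_\Sigma$. Project $z$ to $\hat z\in\hat W$ along a fixed plane in the cone of $F$. The projection is uniformly bi-Lipschitz. The difference $z-\hat z$ stays in that cone under iteration, while $z$ and $\hat z$ approach the orbit of $x$ at the rate of $E$. By domination, $d(z,\hat z)$ is exponentially small in $T_1$. Fix $K_1$ so that it is at most $r^3L^{-T}$.

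The backward orbit of $h^{-1}\hat z$ then follows the orbit of $y$ within $r^2$. So it starts in $B_\Sigma$, and the Jacobians along the two orbits differ by a factor $e^{o(T)}=r^{o(1)}$. Using neutrality, we get
\begin{equation}\label{e.event}
\int_{\hat W\cap B(u,3r/2)}\rho_\Sigma(h^{-1}\hat z)\,d\hat z\ \ge\ r^{d+1}e^{-\eta T}M_0\qquad\text{for all }u\in\Sigma .
\end{equation}

\emph{Step 4: the probability.} With probability at least $1/2$, the simple points near $\overline V$ with $S_{T-n}\zeta_r\ge(a-\eta)T$ have volume at most $C\beta$. In that case $\vol B_\Sigma\le C\beta$ for all $\Sigma$.

Fix $T',\hat x,\Sigma$. Condition on values of the $t_u$, $u\notin\Sigma$, for which $\vol B_\Sigma\le C\beta$. This determines $\hat W$ and $\rho_\Sigma$. The $q$ integrals in \eqref{e.event} are then independent. Each point $h^{-1}\hat z$ has a distribution of density at most $Cr^{-d}$, so each integral has mean at most $Cr^{-d}\beta$. By Markov's inequality, \eqref{e.event} has probability at most $(Cr^{2d+3})^q$.

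There are $(Cr^{-d})^q$ choices of $\Sigma$. There are at most $r^{-K_2}$ choices of $(T',\hat x)$, with $K_2$ independent of $q$. For $q>K_2$ the total probability tends to $0$. So the conclusion holds with probability at least $1/2-o(1)$.
\end{proof}

\begin{prop}\label{p.zero}
For generic $f\in\cU$, $P(f,V)=0$ for every trapping region $V\in\cT$ contained in $U$.
\end{prop}

\begin{proof}
Suppose $P=P(f,V)>0$. Apply Lemma~\ref{l.noise} with $f_r=f$, $\mathcal N=M$, $\zeta_r=0$, $a=0$, $\beta=1$, $p=P+\eta$ and $K=(4d+5)/P$. Take $\eps_1$ as small as we like, which ensures neutrality. We get $m^T(V)\le Cr^\alpha e^{pT}$. By \eqref{e.conv}, $P(g,V)\le P-\alpha/K+4\eta$. So an arbitrarily small perturbation multiplies $P$ by at most $1-\alpha/(8d+10)$. Repeating this, the open sets $\{P(\cdot,V)<1/j\}$ are dense among the maps for which $V$ is trapping.
\end{proof}

\section{Existence of unstable points}\label{s.drop}

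Suppose that Proposition~\ref{p.B} is false. For given $V\subset U$ and $m$, consider the maps having an admissible $V'\subset V$ with no $m$-unstable point in its maximal invariant set. They form an open and dense subset of those in $\cU$ for which $V$ is admissible. Taking nested regions, we get for generic $f\in\cU$:
\begin{itemize}
\item[$(**)$] every admissible $V\subset U$ contains a compact invariant set $\Lambda$ which has a basis of admissible neighborhoods and has no unstable point.
\end{itemize}
By $(*)$, such a set has no periodic point, and each of its ergodic measures has a nonpositive exponent along $F$. By domination, $E$ is uniformly contracted on it. After shrinking $U$ and $\cU$ we are therefore in the setting of Section~\ref{s.count}.

Put $\Psi(A)=\sum_{i=1}^d\log\|\wedge^iA\|$. This function is subadditive under composition. Let $\cL(g,V)$ be the infimum of the numbers $\ell$ such that, for some $N$ and $s>0$,
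\begin{equation}\label{e.level}
Z_N\big(g,V,e^{s(\Psi(Dg^N)-\ell N)}/J_g^N\big)<1 .
\end{equation}
It is finite and upper semicontinuous in $g$. It is uniformly bounded below, because $P\ge0$. Let $\ell_*$ be its infimum over $g\in\cU$ and admissible $V\subset U$. Put $c'=c/(8d^2)$ and $\ell=\ell_*+c'/10$.

Choose a generic $f$ and an admissible $V$ satisfying \eqref{e.level} for this $\ell$ and some $N,s$. Take $\Lambda\subset V$ from $(**)$. Write $\Psi_N=\Psi(Df^N)/N$, and fix $\eps$ so that $\cU$ contains the $3\eps$-ball around $f$. We shall find an admissible pair with $\cL\le\ell-c'/4<\ell_*$, a contradiction.

\subsection{Linear models}
A \emph{model} of length $n$ at $x\in\Lambda$ is a sequence $h_0,\dots,h_{n-1}$ of smooth diffeomorphisms of $T_xM$, supported in the unit ball, such that:
\begin{itemize}
\item each $h_j$ preserves every translate of $F(x)$, and the volume on it;
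\item $\|Df^j(x)\,Dh_j\,Df^j(x)^{-1}-I\|<\eps$.
\end{itemize}
We think of $h_j$ as a perturbation made at time $j$. The \emph{cost} of the model is the mean over the unit ball of $\Psi\big(Df^n(x)\,D(h_{n-1}\cdots h_0)\big)$. Let $b_n(x)$ be the infimum of the costs.

A model can be transported to nearby points, so $b_n$ is upper semicontinuous. Also $b_{n+n'}\le b_n+b_{n'}\circ f^n$. For this, fill almost all of the image of the unit ball at time $n$ with disjoint balls, and place a rescaled model in each.

\begin{lema}\label{l.model}
There is $n$ such that $b_n<\sum_{j<n}\Psi_N\circ f^j-c'n$ on $\Lambda$.
\end{lema}

\begin{proof}
By the semi-uniform subadditive ergodic theorem for upper semicontinuous functions \cite[Appendix A]{Mo}, it suffices to show for each ergodic $\mu$ on $\Lambda$ that
\[
\lim\frac1n\int b_n\,d\mu\le\Psi(\mu)-2c',\qquad\text{where }\Psi(\mu)=\inf_t\frac1t\int\Psi(Df^t)\,d\mu .
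\]
We have $\lambda_1\ge c/d$, and the last exponent in $F$ is nonpositive. So there is $i<\dim F$ with $\lambda_i>0$ and $\Delta:=\lambda_i-\lambda_{i+1}\ge c/d^2$. At a typical point $x$, let $G\subset F$ be the sum of the Oseledets spaces of $\lambda_1,\dots,\lambda_i$. Let $S$ be the sum of the other Oseledets spaces in $F$.

\emph{Rotations.} Fix $\theta>0$ such that any rotation of angle at most $\theta$ in a plane of $F$ is realized, on the ball of radius $1/2$, by a diffeomorphism supported in the unit ball and $\eps$-close to the identity. It suffices to let the angle depend on the radius. This preserves the translates of $F$ and their volume.

There is $l$, depending only on $\theta$, with the following property. If $u,v\in F$ are unit vectors with $|Df^lv|>\frac12|Df^lu|$, then inserting $l+1$ such rotations sends $u$ into the line of $Df^lv$. Indeed, if the lines of $Df^ju$ and $Df^jv$ make an angle at most $\theta$ for some $j\le l$, one rotation suffices. Otherwise pass through the lines of $Df^j(u+\tau_jv)$, where $\tau_j=(\theta/10)(1+\theta^2/10)^j$. Each step needs a rotation of angle less than $\theta$. For $l$ large the last line is $\theta$-close to that of $Df^lv$.

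\emph{Windows.} Let $G'\subset F$ be any $i$-plane at a point of the orbit of $x$. At some later time there are $u$ in the image of $G'$ and $v\in S$ as above. Otherwise, taking limits along the forward orbit, we would get a dominated splitting on the support of $\mu$ with top bundle of dimension $i$. This contradicts $(*)$. By compactness, the waiting time is bounded independently of $G'$.

\emph{Repeated attempts.} Call a point of the unit ball \emph{successful} if the perturbed derivative sends $G$ to a plane very close to one which meets $S$ nontrivially. Divide the unsuccessful region, up to a set of small volume, into small open pieces on which the current image of $G$ is nearly constant. For each piece wait for a window. Then perform the $l+1$ rotations in turn, each on a family of disjoint balls filling most of the set where the previous ones were realized. A proportion at least $2^{-(d+1)(l+1)}$ of the piece becomes successful, and we perturb it no further. After boundedly many attempts half of the ball is successful. The total time $t(x)$ does not depend on the precision required.

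\emph{The gain.} Use this perturbation in the middle of the orbit segment from $f^{-n}x$ to $f^nx$, with $n\gg t(x)$ and with precision chosen after $n$. Put $\Lambda_j=\lambda_1+\dots+\lambda_j$. At every point, the perturbed product $B$ satisfies $\log\|\wedge^jB\|\le2n\Lambda_j+o(n)$. At a successful point we have more. The line $\wedge^iG$ grows at rate at most $\Lambda_i-\Delta$ during the second half, and its Oseledets complement does so during the first half. Thus $\log\|\wedge^iB\|\le2n\Lambda_i-n\Delta+o(n)$ there. Hence
\[
\limsup\frac1{2n}b_{2n}(f^{-n}x)\le\Psi(\mu)-\Delta/4\le\Psi(\mu)-2c' .
\]
Integrate and use Fatou's lemma.
\end{proof}

Fix this $n$. By compactness, finitely many models, transported to nearby points, achieve the inequality on a neighborhood of $\Lambda$. Here we extend $F$ continuously to that neighborhood. The remaining constants are chosen in this order: $K$ large, $\eta$ small, the towers, the region $V_1$, then $\eps_1$, and finally $r$.

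\subsection{Installing the models}
The set $\Lambda$ is finite-dimensional and has no periodic point. So it has a basis of relatively open sets whose boundaries are null for all invariant measures \cite{K,L}.

This gives uniform Rokhlin towers. Take $n'\gg n$. Cover $\Lambda$ by finitely many such sets $A_j$, each disjoint from its first $n'$ iterates. Starting from $A_1$, add successively the points of $A_j$ whose iterates of order in $(-n',n')$ avoid the set already built. The resulting set has null boundary and return times in $[n',2n']$. Cut its columns into blocks of length $n$, divide their bases into small pieces with null boundary, and shrink the pieces slightly.

Thickening in $M$, we get open sets $B'\Subset B''$ as close to $\Lambda$ as we wish, such that $f^j(\overline{B''})$, $0\le j<n$, are disjoint. If $V_1$ is a small admissible neighborhood of $\Lambda$ and $g$ is $C^0$-close to $f$, every long $g$-orbit in $V_1$ spends a proportion at least $1-\eta$ of its time in segments of length $n$ starting in $B'$. Let $\chi:M\to[0,1]$ be continuous, equal to $1$ on $B'$ and supported in $B''$.

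Place in $B''$ disjoint balls whose radii are small fixed multiples of $r$, so that they fill a proportion $1-\eta$ of each ball of radius $\eps_1r$ meeting the support of $\chi$. In each ball install a rescaled model, by setting $f_r=f\circ(f^jh_jf^{-j})$ on its $j$-th image. Put $f_r=f$ elsewhere, and
\[
\zeta_r=\chi\cdot\Big(\Psi(Df_r^n)-\sum_{j<n}\Psi_N\circ f^j\Big).
\]
Then $|\zeta_r|\le Cn$. The mean of $\zeta_r$ on a ball $B(y,\eps_1r)$ is at most $-0.9\,c'n\chi(y)+o(1)$.

Let $\mathcal N$ be the complement of a small closed neighborhood of $\bigcup_{j=1}^{n-1}f^j(\overline{B''})$. It contains $\overline{B''}$ and meets every orbit segment of length $n$. Form $g=h\circ f_r$ as in Lemma~\ref{l.noise}. The random part does not act inside a tower, so it does not interfere with the models. We have $g\in\cU$.

At each point of $V_1$, the derivative of $g$ sends the extension of $F$ nearly to itself, with nearly the same Jacobian as $f$. This uses that the models preserve $F$ and its volume. The errors tend to $0$ as $B''$ and $V_1$ shrink towards $\Lambda$ and $\eps_1,r\to0$. By domination, $g$ is then $\eta$-neutral on $V_1$.

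\subsection{End of the proof of Proposition~\ref{p.B}}
The measures $m^T$ now refer to $V_1$. We discard two sets of points.

First apply \eqref{e.iter} to the inequality \eqref{e.level}, once for each residue modulo $N$. It gives
\[
m^T\{S_T\Psi_N\ge\ell T\}\le Ce^{-a_0T},
\]
where $a_0>0$ depends only on $f,V,N,s$.

Second, fix $y$ and reveal the vectors $t_u$ as its orbit meets them. As long as the orbit is simple, each arrival near the support of $\chi$ uses a new vector with $\chi_u=1$. So the position is conditionally uniform on a ball of radius $\eps_1r$, up to a negligible error in the density. Along a simple orbit, the conditional means of $\zeta_r$ add up to at most $-0.8c'T$. Apply Azuma's inequality \cite{AS}, stopping when simplicity fails. The hypothesis of Lemma~\ref{l.noise} holds with $a=-c'/2$ and $\beta=e^{-a_1T}$, where $a_1>0$ depends only on $n$ and $\cU$. By Proposition~\ref{p.zero} we may take $p=\eta$. Choose $K>(8d+8)/a_1$. We obtain a map $g$ for which the set
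\[
\mathcal E=\{S_T\Psi_N\ge\ell T\}\cup\{S_{T-n}\zeta_r\ge-c'T/2\}
\]
satisfies $m^T(\mathcal E)\le e^{-a_2T}$, with $a_2>0$ independent of the small number $\eta$.

Cut an orbit at the towers starting in $B'$ and use subadditivity. For $\eta$ and $\eps_1$ small,
\[
\Psi(Dg^T)\le S_T\Psi_N+S_{T-n}\zeta_r+c'T/20 .
\]
Two points of a local leaf are $r^2$-close after $C\log(1/r)$ steps. So the right side varies on a local leaf by at most $CnT/K+o(T)$. This is below $c'T/20$ if $K$ was chosen large. Thus $\Psi(Dg^{T+T_0})\le(\ell-c'/3)T$ on every leaf whose image by $g^{T_0}$ is not contained in $\mathcal E$.

Apply \eqref{e.conv} to the weight $w=\exp\big(s'[\Psi(Dg^{T+T_0})-(\ell-c'/4)(T+T_0)]\big)$. We get
\[
Z_{T+T_0}(g,V_1,w/J_g^{T+T_0})\le Ce^{2\eta T}\big(e^{\eta T-s'c'T/12}+e^{C_1s'T-a_2T}\big),
\]
where $C_1$ depends only on $L,d,\ell$. Take $s'=a_2/(2C_1)$. It does not depend on $\eta$, so we may assume $\eta<\min(s'c',a_2)/100$. For small $r$ the right side is less than $1$. Hence $\cL(g,V_1)\le\ell-c'/4$. Since $g$ is $C^0$-close to $f$, the region $V_1$ is admissible for $g$. This contradicts the definition of $\ell_*$, and completes the proofs of Proposition~\ref{p.B} and of the Main Theorem. \qed

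\section{Trapping regions in dimension three}\label{s.three}

\begin{proof}[Proof of the Corollary]
Let $f$ be generic. We may assume that the trapping region $U$ is in $\cT$, contains no sink, and contains finitely many sources. Having a sink in $U$ is an open condition. So, by genericity, no map near $f$ has one.

A chain transitive set of a generic diffeomorphism has a dominated splitting or lies in the closure of the sinks and sources \cite{ABC1}. Hence every quasi-attractor in $U$ has a dominated splitting $E\oplus F$ with $\dim F\le2$. If all of them have periodic points, Lemma~\ref{l.iso} concludes. Otherwise let $\Lambda$ be an aperiodic one. By the Main Theorem it suffices to show that $\Lambda$ is volume expanding.

If it is not, some ergodic measure $\mu$ on $\Lambda$ has a nonpositive sum of exponents along $F$. Let $F'\subset F$ be the top bundle of the finest dominated splitting of its support.

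Suppose that the sum of the exponents along $F'$ is positive. Then $\dim F'=1$ and $\lambda_1>0>\lambda_2$. By \cite[Proposition 1.4]{C} the class $\Lambda$ contains a periodic point, which is excluded.

So that sum is nonpositive. By \cite[Theorem 3.8]{ABC2}, the measure, its support and its exponents are approximated by those of periodic orbits. By \cite{BGV} and Franks' lemma, a small perturbation makes the exponents of such an orbit along $F'$ equal, and then negative. This creates a sink in $U$, a contradiction.
\end{proof}

\end{document}
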